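# Sharp rate of entropic relaxation for Kac's walk, uniformly in the number of particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dolera and Regazzini [*Ann. Appl. Probab.* **20** (2010) 430–461] showed that the fourth cumulant of the initial datum decides the exact rate of relaxation for the Kac equation. We solve the corresponding problem for the entropy of Kac's $N$-particle walk. For regular initial data with enough moments, the relative entropy is at most $CNe^{-2\Delta_Nt}$ for all $t\ge0$, where $\Delta_N$ is the spectral gap and $C$ does not depend on $N$. A lower bound of the same order holds when the fourth cumulant does not vanish. For conditioned tensor products this gives cutoff in total variation at time $\log N$, with a bounded window. The proof combines a random weighted sum representation of the logarithmic derivative of the density with an entropy production inequality whose leading constant is optimal.

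## 1. Introduction

Kac (1956) proposed to study the relaxation of a gas through a random walk on the sphere $\mathbb S_N:=\{v\in\mathbb R^N:|v|^2=N\}$. At rate $N$, a pair of coordinates is chosen at random and rotated by a uniform angle. Let $\sigma_N$ be the uniform probability on $\mathbb S_N$, and let $\Pi_{ij}$ denote averaging over the rotations of the $(i,j)$ plane. The density $F_t$ of the walk with respect to $\sigma_N$ solves the *master equation*

$$\partial_tF_t=\mathcal L_NF_t,\qquad \mathcal L_N:=\frac2{N-1}\sum_{i<j}(\Pi_{ij}-I).\tag{1}$$

Kac conjectured that the spectral gap of $\mathcal L_N$ in $L^2(\sigma_N)$ is bounded away from zero. This was proved by Janvresse (2001). Carlen, Carvalho and Loss (2003) and Maslen (2003) found its exact value,

$$\Delta_N=\frac{N+2}{2(N-1)}\qquad(N\ge2).\tag{2}$$

The physically relevant data are *chaotic*, that is, their marginals of fixed order are asymptotically products. Their $L^2$ norm is typically exponential in $N$, so (2) gives no information before times of order $N$. On the other hand, the entropy $H(F):=\int F\log F\,d\sigma_N$ of such data is of order $N$. The problem is therefore to decide whether $H(F_t)\le CNe^{-ct}$ for a natural class of chaotic data, and whether the spectral gap determines $c$. See Section 1.4 of Carlen, Carvalho, Le Roux, Loss and Villani (2010), and the fourth question in the account of Kac's program given by Mischler and Mouhot (2013).

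A linear inequality between $H$ and the entropy production $D(F):=-\int\log F\,\mathcal L_NF\,d\sigma_N$ cannot answer this question. Villani (2003) proved that $D\ge\frac2{N-1}H$. Einav (2011) showed that the order is essentially right, and Gao, Wang and Xia (2026) proved that the constant is optimal. Carlen, Carvalho and Einav (2018) obtained better inequalities, under conditions which are not known to be preserved by (1).

Mischler and Mouhot (2013) established relaxation bounds independent of $N$ for three-dimensional collisions, but these bounds are not exponential. Exponential decay is known for a subsystem in contact with a reservoir at equilibrium; see Bonetto, Geisinger, Loss and Ried (2018). Feng, Liu and Wang (2026) give time-uniform entropy estimates for the Landau particle system. In total variation, Pillai and Smith (2017) showed that the worst-case mixing time of (1) is of order $\log N$. Jain and Mizgerd (2026) proved cutoff for the walk started with all the energy on one particle. To our knowledge, no exponential bound on $H(F_t)/N$, uniform in $N$, has been published for (1) with chaotic data.

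We prove such a bound with the exact exponent $2\Delta_N$. The plan comes from Dolera and Regazzini (2010), hereafter DR, who treat the limiting Kac equation. Following McKean (1966), they write the solution as the law of a sum with random weights, whose power sums decay at explicit rates. They expand around the Gaussian where the weights are small and discard the remaining event by means of a higher power sum. The fourth cumulant then appears as the leading coefficient.

With $N$ particles, fixing the collisions and their angles produces a rotation, which leaves the entropy unchanged. We therefore apply the idea of DR to the *logarithmic derivative* of the density. This is the conditional expectation of a random weighted sum, and a high power sum of the weights decays strictly faster than $e^{-t}$. Up to a negligible error, the conditional law of each particle is then close enough to equilibrium for a second-order expansion, and (2) becomes applicable.

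Section 2 states the results. Section 3 describes the random weights and the expansion of the entropy. The theorems are proved in Section 4, and the lemmas of Section 3 in the Appendix.

## 2. Presentation of the new results

A density on $\mathbb S_N$ is called *symmetric* if it is invariant under permutations of the coordinates. Write $x_i:=v_i^2$ for the energies, and let

$$\tilde F(v):=2^{-N}\sum F(\pm v_1,\dots,\pm v_N)$$

be the average of $F$ over all changes of sign. We say that a symmetric probability density $F_0$ satisfies condition $(\mathrm H_M)$ if the following holds.

> $(\mathrm H_M)$ One has $\tilde F_0(v)=h_0(x_1,\dots,x_N)$, where $h_0$ is positive, of class $C^1$ and homogeneous of degree zero on $[0,\infty)^N\setminus\{0\}$, and
> $$\int\big(x_1^{252}+x_1|\partial_1\log h_0(x)|^{252}\big)F_0\,d\sigma_N\le M.$$

Homogeneity only fixes the extension of $h_0$ off the sphere. The counterpart of the fourth cumulant is

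$$\kappa_N:=\int v_1^4F_0\,d\sigma_N-\frac{3N}{N+2}.$$

**Theorem 2.1.** *There is an absolute constant $N_0$ with the following property. For every $M$ there are $c,C>0$ such that, if $N\ge N_0$ and $F_0$ satisfies $(\mathrm H_M)$, then*

$$c\,\kappa_N^2\,Ne^{-2\Delta_Nt}\le H(F_t)\le C\,Ne^{-2\Delta_Nt}\qquad(t\ge0).\tag{3}$$

No closeness to equilibrium is assumed, and $F_0$ need not be chaotic. The upper bound rests on a functional inequality. Put $\Lambda_{ij}:=v_i\partial_{v_j}-v_j\partial_{v_i}$ and

$$\Theta(F):=\int|\Lambda_{12}\log F|^{12}F\,d\sigma_N.$$

**Theorem 2.2.** *There is an absolute constant $C$ such that, for every $N\ge2$, every $\varepsilon\in(0,1]$ and every positive symmetric probability density $F$ of class $C^1$ on $\mathbb S_N$,*

$$(1-\varepsilon)\,2\Delta_NH(F)\le D(F)+C\varepsilon^{-60}N\,\Theta(F).\tag{4}$$

The constant $2\Delta_N$ cannot be increased. Indeed, take $F=1+\tau\sum_i\big(v_i^4-\frac{3N}{N+2}\big)$ and let $\tau\to0$. Then $D/H\to2\Delta_N$, while $H$ is of order $\tau^2$ and $\Theta=O(\tau^{12})$.

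We next turn to the standard chaotic data. Let $f$ be a continuous probability density on $\mathbb R$ with $\int v^2f=1$. Suppose that $\tilde f(v):=\{f(v)+f(-v)\}/2$ equals $e^{-W(v^2)}$, where $W\in C^1[0,\infty)$ and

$$\int\big(v^{504}+v^2|W'(v^2)|^{252}\big)f(v)\,dv<\infty.\tag{5}$$

This is the case, for instance, if $f$ has moments of every order and $W'$ grows at most polynomially. Set $\kappa_4:=\int v^4f-3$, the fourth cumulant of $\tilde f$.

**Theorem 2.3.** *Let $F_0^N$ be the probability density on $\mathbb S_N$ proportional to $\prod_if(v_i)$, and put $d_N(t):=\frac12\int|F_t^N-1|\,d\sigma_N$. Then the following statements hold, with constants depending only on $f$.*

(i) *The bounds (3) hold for all large $N$, and $\kappa_N\to\kappa_4$.*

(ii) *If $\kappa_4\neq0$, then for every $s\ge0$,*
$$\limsup_{N\to\infty}d_N(\log N+s)\le Ce^{-s/2},\qquad\liminf_{N\to\infty}d_N(\log N-s)\ge1-Ce^{-s}.$$

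(iii) *Let $f_t$ be the solution, with initial datum $f$, of the Kac equation*
$$\partial_tf_t(v)=\frac1\pi\int_0^{2\pi}\!\!\int_{\mathbb R}\big[f_t(v\cos\theta-w\sin\theta)f_t(v\sin\theta+w\cos\theta)-f_t(v)f_t(w)\big]\,dw\,d\theta.$$
*Its entropy relative to the standard Gaussian is at most $Ce^{-t}$.*

Time runs twice as fast here as in DR. By Pinsker's inequality, (iii) thus gives their rate $e^{-t/4}$ for this class of data. The rate is now deduced from the spectral gap of the particle system, as Kac intended.

The exponents in $(\mathrm H_M)$, (4) and (5) are not optimized. We do not treat data with merely finite entropy or three-dimensional collisions, and we do not identify the cutoff profile.

## 3. Preliminaries

In this section, in Section 4.1 and in the Appendix, $C$ denotes an absolute constant which may change from line to line.

### 3.1. Random weights and the logarithmic derivative

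After a collision, the pair $(v_i,v_j)$ becomes $\sqrt{x_i+x_j}\,(\cos\theta,\sin\theta)$, with $\theta$ uniform and independent of the past. Hence the energies undergo the linear map

$$T:(z_i,z_j)\mapsto\big(\beta(z_i+z_j),(1-\beta)(z_i+z_j)\big),\qquad\beta:=\cos^2\theta,$$

which leaves the other coordinates fixed. Let $K_t$ be the ordered product of these maps up to time $t$. It is a column-stochastic matrix, independent of the initial state, and $x(t)=K_tx(0)$. This is the energy exchange dynamics of Kipnis, Marchioro and Presutti (1982), with arcsine splitting. Hauray (2016) used it to couple two Kac walks.

The two signs produced by a collision are uniform and independent of $\beta$. Given the initial state, the collision times, the pairs and the $\beta$'s, the signs of the particles that have collided are therefore independent and uniform. Each particle collides at rate $2$. The chain rule and the convexity of entropy give

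$$0\le H(F_t)-H(\tilde F_t)\le(\log2)Ne^{-2t}.\tag{6}$$

Moreover, $\tilde F_t$ solves (1). By reversibility, $\tilde F_t=h_t(x)$ with $h_t(x):=\mathsf E\,h_0(K_tx)$, which is again positive, $C^1$ and homogeneous of degree zero. Define

$$a_i^t:=\partial_i\log h_t,\qquad q_i^t:=x_ia_i^t.$$

Euler's identity gives $\sum_iq_i^t=0$.

**Lemma 3.1.** *Let $x(0)$ be the energy vector of a point with law $F_0\sigma_N$, and put $Q(t):=K_t\,q^0(x(0))$. Then*

$$q^t(x(t))=\mathsf E[\,Q(t)\mid x(t)\,].\tag{7}$$

Representations of a logarithmic derivative as a conditional expectation underlie the inequality of Stam (1959) and the monotonicity of Fisher information found by McKean (1966).

For $z\in\mathbb R^N$, put $\mathfrak m_r(z):=N^{-1}\sum_iz_i^r$, and let $\mathcal G$ be the generator of $t\mapsto K_tz$. As in DR, set $\alpha_s:=\frac1{2\pi}\int_0^{2\pi}|\cos\theta|^sd\theta$, so that $\mathsf E\beta^r=\alpha_{2r}$. The binomial formula gives, for integers $r\ge2$,

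$$\mathcal G\mathfrak m_r=-2(1-2\alpha_{2r})\mathfrak m_r+\frac{2\alpha_{2r}}{N-1}\sum_{k=1}^{r-1}\binom rk\big(N\mathfrak m_k\mathfrak m_{r-k}-\mathfrak m_r\big).\tag{8}$$

This replaces the identity for the power sums of McKean's weights used in DR. For $r=2$, the leading rate is $1/2$. For $r=6$, it is $2(1-2\alpha_{12})=281/256$, which exceeds $1=\lim_N2\Delta_N$.

**Lemma 3.2.** (i) *If $N$ exceeds an absolute constant and $\sum_iz_i=0$, then $\mathsf E\,\mathfrak m_6(K_tz)\le Ce^{-1.08t}\mathfrak m_6(z)$.*

(ii) *If $x_i\ge0$ and $\mathfrak m_1(x)=1$, then $\mathsf E\,\mathfrak m_r(K_tx)\le\mathfrak m_r(x)+C_r$ for every integer $r\ge2$, where $C_r$ depends only on $r$.*

(iii) *For such $x$, the function $Z:=\mathfrak m_2-\frac{3N}{N+2}$ satisfies $\mathcal GZ=-\Delta_NZ$ and $\mathcal G(Z^2)\le-2\Delta_NZ^2+4\mathfrak m_4/N$.*

### 3.2. Second-order expansion of the entropy

Let $n\ge2$. Norms and scalar products without subscript refer to $L^2(\sigma_n)$, and $\nabla$ is the gradient on $\mathbb S_n$. For a positive $C^1$ probability density $G$ on $\mathbb S_n$, put

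$$J(G):=\int|\nabla\log G|^{12}G\,d\sigma_n.$$

**Lemma 3.3.** *Let $0<\eta\le1/2$, $U:=\{|G-1|>\eta\}$ and $\rho:=C_0\eta^{-12}J(G)$, where $C_0\ge1$ is a suitable absolute constant.*

(i) *One has $\|\sqrt G-1\|^2\le H(G)\le J(G)^{1/6}$. In particular, $H(G)\le\rho$ if $J(G)>\eta^{12}$.*

(ii) *If $J(G)\le\eta^{12}$, then*
$$\int_U(1+G)(1+v_1^2+\log_+G)\,d\sigma_n\le\rho,\qquad H(G)\le\Big(\frac12+C\eta\Big)\int_{U^c}(G-1)^2d\sigma_n+\rho.$$(iii) *In all cases, $H(G)\le(2+C\eta)\operatorname{Var}_{\sigma_n}(\sqrt G)+\rho$.*

The next lemma shows that a sum of one-particle functions is almost uncorrelated with the energy of the particles involved, once its component along that energy has been removed. The estimate of $\|S\|$ uses the correlation operator of Carlen, Carvalho and Loss (2003).

**Lemma 3.4.** *Let $2\le\ell\le n$, and let $w=w(v_1)\in L^2(\sigma_n)$ have mean zero. Put $S:=\sum_{i\le\ell}w(v_i)$, and let $P$ be the conditional expectation under $\sigma_n$ given $R:=v_1^2+\dots+v_\ell^2$. Then*

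$$\|S\|^2\le(\ell+3)\|w\|^2,\qquad\|PS\|^2\le3\|w\|^2+2\ell\,\langle w,v_1^2\rangle^2.$$

## 4. Proofs of the main results

We prove Theorem 2.2 first and deduce the other two theorems from it.

### 4.1. Proof of Theorem 2.2

The argument conditions on one particle at a time, as do the spectral gap proofs of Janvresse (2001) and Carlen, Carvalho and Loss (2003).

Let $G$ be a positive symmetric $C^1$ probability density on $\mathbb S_n$. Write $G_\ell$ for its conditional expectation under $\sigma_n$ given $v_1,\dots,v_\ell$, and put

$$\mathcal E(G):=\|\sqrt G-\Pi_{12}\sqrt G\|^2.$$

*Step 1: elementary comparisons.* By symmetry, $-\langle\sqrt G,\mathcal L_n\sqrt G\rangle=n\mathcal E(G)$. Hence the inequality $(y-z)(\log y-\log z)\ge4(\sqrt y-\sqrt z)^2$ and (2) give

$$D(G)\ge4n\mathcal E(G),\qquad\operatorname{Var}_{\sigma_n}(\sqrt G)\le\frac n{\Delta_n}\mathcal E(G).\tag{9}$$

The quantity $2\mathcal E(G)$ is the average of $\|\sqrt{G\circ O}-\sqrt G\|^2$ over the rotations $O$ of the $(1,2)$ plane. Since $(\sqrt y-\sqrt z)^2$ is jointly convex,

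$$\mathcal E(G_\ell)\le\mathcal E(G)\qquad(2\le\ell\le n).\tag{10}$$

We also claim that

$$J(G)\le n^6\Theta(G),\qquad J(G_1)\le\Theta(G).\tag{11}$$

The first bound follows from $|\nabla g|^2=n^{-1}\sum_{i<j}(\Lambda_{ij}g)^2$, Jensen's inequality and symmetry.

For the second, put $Y(g):=(\Lambda_{1j}g)_{j\ge2}$. If $O$ is an orthogonal map of the last $n-1$ coordinates, then $|Y(g\circ O)|=|Y(g)|\circ O$. Since $G_1$ is the average of $G\circ O$ over such maps,

$$|\nabla\log G_1|=n^{-1/2}\frac{|Y(G_1)|}{G_1}\le n^{-1/2}\,\mathsf E_G\big[\,|Y(\log G)|\ \big|\ v_1\big],$$

where $\mathsf E_G$ refers to the law $G\sigma_n$. Jensen's inequality and symmetry complete the proof of (11).

Combining Lemma 3.3(iii), for $\eta=\ell^{-2}$, with (9) and (11), we obtain

$$H(G)\le(1+C\ell^{-2})\frac{2n}{\Delta_n}\mathcal E(G)+C\ell^{30}\Theta(G)\qquad(2\le n\le\ell).\tag{12}$$

*Step 2: the entropy of one particle.* We show that, for $2\le\ell\le n$,

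$$H(G_1)\le(1+C\ell^{-1/2})\,4\mathcal E(G)+C\ell^{-3/2}H(G_\ell)+C\ell^{25}\Theta(G).\tag{13}$$

Apply Lemma 3.3 to $G_1$, with $\eta=\ell^{-2}$. By (11), $\rho\le C_0\ell^{24}\Theta(G)$. If $J(G_1)>\eta^{12}$, part (i) of the lemma gives (13). Suppose then that $J(G_1)\le\eta^{12}$, so that $\rho\le C_0$. Define

$$\phi:=(G_1-1)\mathbf 1_{U^c},\qquad w:=\phi-\int\phi\,d\sigma_n,\qquad X:=\|\phi\|.$$

Then $|w|\le2\eta$, $\|w\|\le X$ and $\langle G_1-1,w\rangle=X^2$.

By symmetry and the energy constraint, $\int v_1^2G_1\,d\sigma_n=1$. Hence Lemma 3.3(ii) yields

$$|\langle w,v_1^2\rangle|=\Big|\int_U(G_1-1)(v_1^2-1)\,d\sigma_n\Big|\le\rho.\tag{14}$$

Take $S$, $R$ and $P$ as in Lemma 3.4, and put $u:=\sqrt{G_\ell}$. Since $G_\ell-1=2(u-1)+(u-1)^2$,

$$\ell X^2=\langle G_\ell-1,S\rangle=2\langle u-Pu,S\rangle+2\langle u-1,PS\rangle+\int(u-1)^2S\,d\sigma_n.\tag{15}$$

Given $R$, the vector $(v_1,\dots,v_\ell)$ is uniform on a sphere. The gap $\Delta_\ell\ge1/2$ on that sphere, together with (10), gives

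$$\|u-Pu\|^2\le2\ell\,\mathcal E(G).$$

Put $\delta:=H(G_\ell)/\ell$. Then $\|u-1\|^2\le\ell\delta$ by Lemma 3.3(i), and $|S|\le2/\ell$. Insert these bounds, Lemma 3.4 and (14) into (15), and divide by $\ell$. The result is $X^2\le bX+b'$, where

$$b:=\sqrt{8(1+3/\ell)\mathcal E(G)}+\sqrt{12\delta/\ell},\qquad b':=\rho\sqrt{8\delta}+2\delta/\ell.$$

It follows that $X^2\le b^2+2b'$. Now

$$b^2\le(1+\ell^{-1/2})\,8(1+3/\ell)\mathcal E(G)+(1+\ell^{1/2})\,12\delta/\ell,\qquad b'\le3\delta/\ell+2\ell\rho^2.$$

Since $\rho^2\le C_0\rho$, we arrive at

$$X^2\le(1+C\ell^{-1/2})\,8\mathcal E(G)+C\ell^{-1/2}\delta+C\ell\rho.$$

By Lemma 3.3(ii), $H(G_1)\le(\frac12+C\eta)X^2+\rho$. This proves (13).

*Step 3: summation over the particles.* Fix $\ell\ge2$ and suppose first that $N>\ell$. Let $F^{(k)}$ be the conditional expectation of $F$ under $\sigma_N$ given $v_1,\dots,v_k$, and put $H_k:=H(F^{(k)})$. Thus $0=H_0\le H_1\le\dots\le H_N=H(F)$.

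For $0\le k\le N-\ell$, set $n:=N-k$ and $\bar x:=n^{-1}(N-v_1^2-\dots-v_k^2)$, and define

$$G^k(y):=\frac{F(v_1,\dots,v_k,\sqrt{\bar x}\,y)}{F^{(k)}(v_1,\dots,v_k)}\qquad(y\in\mathbb S_n).$$

This is a positive symmetric $C^1$ probability density on $\mathbb S_n$. Let $\mathsf E$ denote averaging over $(v_1,\dots,v_k)$ under $F\sigma_N$. Rotations commute with dilations, so symmetry and the chain rule give

$$\mathsf E\,\mathcal E(G^k)=\mathcal E(F),\qquad\mathsf E\,\Theta(G^k)=\Theta(F),\qquad\mathsf E\,H(G^k_j)=H_{k+j}-H_k\quad(1\le j\le n).$$

Consequently,

$$H(F)=\sum_{k=0}^{N-\ell-1}\mathsf E\,H(G_1^k)+\mathsf E\,H(G^{N-\ell}).$$

Apply (13) to each term of the sum. Apply (12) to the last term, noting that $2\ell/\Delta_\ell\le4\ell$. Since $\sum_k(H_{k+\ell}-H_k)\le\ell H(F)$, we obtain

$$H(F)\le(1+C\ell^{-1/2})\,4N\mathcal E(F)+C\ell^{-1/2}H(F)+C\ell^{30}N\Theta(F).$$

Here $4N\mathcal E(F)\le D(F)$ by (9), and $2\Delta_N\le1+3/\ell$. Therefore

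$$(1-C\ell^{-1/2})H(F)\le(1+C\ell^{-1/2})\frac{D(F)}{2\Delta_N}+C\ell^{30}N\Theta(F).\tag{16}$$

If $N\le\ell$, then (16) follows directly from (12) and (9). Choosing $\ell=\lceil C'\varepsilon^{-2}\rceil$, with $C'$ a large absolute constant, gives (4). $\square$

### 4.2. Proof of Theorem 2.1

In this subsection constants may depend on $M$. Take $N_0$ so large that Lemma 3.2(i) applies and $2\Delta_N\le1.01$ for $N\ge N_0$. Write $\mathsf E_t$ for expectation under $\tilde F_t\sigma_N$, and omit the superscript $t$ from $a_i^t$ and $q_i^t$.

*A priori bounds.* Lemma 3.2(ii) gives

$$\sup_{t\ge0}\mathsf E_t\,x_1^{252}\le C.\tag{17}$$

For $p\ge1$, the function $(x,z)\mapsto|z|^p/x^{p-1}$ is convex and homogeneous of degree one, hence subadditive. A collision replaces two terms of $\sum_i|Q_i(t)|^p/x_i(t)^{p-1}$ by terms whose total is $|Q_i+Q_j|^p/(x_i+x_j)^{p-1}$. This sum is therefore nonincreasing in $t$. By (7), Jensen's inequality and symmetry,

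$$\mathsf E_t\,x_1|a_1|^{252}\le\mathsf E_0\,x_1|a_1|^{252}\le M.\tag{18}$$

Since $\mathsf E_0x_1=1$, all lower powers of $|a_1|$ are also controlled with the weight $x_1$. In particular,

$$\mathsf E_0\,q_1^6\le(\mathsf E_0\,x_1a_1^{12})^{1/2}(\mathsf E_0\,x_1^{11})^{1/2}\le C.$$

The coordinates of $Q(0)$ add up to zero. Hence (7) and Lemma 3.2(i) yield

$$\mathsf E_t\,q_1^6\le\mathsf E\,\mathfrak m_6(Q(t))\le Ce^{-1.08t}.\tag{19}$$

*Decay of the remainder.* We have $\Lambda_{12}\log\tilde F_t=2v_1v_2(a_2-a_1)$. By symmetry, $\Theta(\tilde F_t)\le C\,\mathsf E_t[x_1^6a_1^{12}x_2^6]$. Write

$$x_1^6a_1^{12}x_2^6=(q_1^6)^{19/20}\,\big(x_1|a_1|^{252}\big)^{1/40}\,\big(x_1^{11}x_2^{240}\big)^{1/40}.$$

Hölder's inequality and (17)–(19) give

$$\Theta(\tilde F_t)\le Ce^{-1.026t}.\tag{20}$$

*The upper bound.* The logarithmic Sobolev inequality (22) below gives

$$H(\tilde F_0)\le\int|\nabla\log\tilde F_0|^2\tilde F_0\,d\sigma_N=4N\,\mathsf E_0\,x_1a_1^2\le CN.$$

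Also, $\frac d{dt}H(\tilde F_t)=-D(\tilde F_t)$. Apply (4) with $\varepsilon=e^{-t/6000}$, so that $\varepsilon^{-60}=e^{0.01t}$. In view of (20), the function $y(t):=e^{2\Delta_Nt}H(\tilde F_t)$ satisfies

$$y'(t)\le1.01\,e^{-t/6000}\,y(t)+CNe^{-0.006t}.$$

Both coefficients are integrable on $[0,\infty)$, so Gronwall's lemma gives $y(t)\le CN$. Together with (6), this proves the upper bound in (3).

*The lower bound.* Carlen, Lieb and Loss (2004) proved that, for every probability density on the sphere, the entropies of the $N$ one-coordinate marginals, relative to those of $\sigma_N$, add up to at most twice the total entropy. Thus $g_t:=F_t^{(1)}$ satisfies

$$H(g_t)\le2H(F_t)/N.\tag{21}$$

By Lemma 3.2(iii), $\int(g_t-1)v_1^4\,d\sigma_N=\kappa_Ne^{-\Delta_Nt}$. The Cauchy–Schwarz inequality and (17) now give

$$\kappa_N^2e^{-2\Delta_Nt}\le\|\sqrt{g_t}-1\|^2\cdot2\int(g_t+1)v_1^8\,d\sigma_N\le CH(g_t).$$

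Combining this with (21) completes the proof. $\square$

### 4.3. Proof of Theorem 2.3

(i) By (5), $\tilde f'$ is integrable, so $\tilde f$ is bounded. Let $s_n$ be the density of the sum of the squares of $n$ independent variables with density $f$. Then $s_1\in L^{3/2}$, and $s_3$ is bounded and continuous by Young's inequality.

We use Gnedenko's local limit theorem: for independent, identically distributed summands with finite positive variance, the densities of the standardized sums converge uniformly to the Gaussian density as soon as one of them is bounded; see Chapter VII of Petrov (1975). The marginal of order $k$ of $F_0^N\sigma_N$ has Lebesgue density

$$\prod_{i\le k}f(v_i)\cdot\frac{s_{N-k}(N-v_1^2-\dots-v_k^2)}{s_N(N)}.$$

For fixed $k$ and large $N$, the last ratio is uniformly bounded, and it tends to $1$ pointwise. Hence the data are chaotic. By dominated convergence, $\kappa_N\to\kappa_4$ and $\operatorname{Var}Z(x(0))\to0$.

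We may take $h_0(x)$ proportional to $\exp\{-\sum_iW(Nx_i/\sum_jx_j)\}$. On the sphere,

$$a_i^0=-W'(x_i)+N^{-1}\sum_jx_jW'(x_j).$$

Jensen's inequality and symmetry give $\mathsf E_0\,x_1|a_1|^{252}\le2^{252}\,\mathsf E_0\,x_1|W'(x_1)|^{252}$. By (5), condition $(\mathrm H_M)$ holds for all large $N$, with $M$ independent of $N$. Theorem 2.1 applies.

(ii) The first bound follows from (3), from $2\Delta_N\ge1$ and from Pinsker's inequality $2d_N(t)^2\le H(F_t^N)$.

For the second, we use the eigenfunction $Z$ as a distinguishing statistic, following Wilson (2004). Lemma 3.2(iii) and (17) give

$$\mathsf E\,Z(x(t))=\kappa_Ne^{-\Delta_Nt},\qquad\operatorname{Var}Z(x(t))\le e^{-2\Delta_Nt}\operatorname{Var}Z(x(0))+C/N.$$

The same estimates for the stationary walk show that, under $\sigma_N$, $Z$ has mean zero and variance at most $C/N$. Apply Chebyshev's inequality, under both laws, to the event $\{|Z|>|\kappa_N|e^{-\Delta_Nt}/2\}$. This yields

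$$1-d_N(t)\le\frac4{\kappa_N^2}\Big(\operatorname{Var}Z(x(0))+\frac{Ce^{2\Delta_Nt}}N\Big).$$

At $t=\log N-s$, we have $e^{2\Delta_Nt}/N\le Ce^{-s}$, and the claim follows.

(iii) By the propagation of chaos theorem of Kac (1956), the first marginal of $F_t^N\sigma_N$ converges weakly to $f_t(v)\,dv$. The first marginal of $\sigma_N$ converges to the standard Gaussian. By (21) and (3), the relative entropy of the former marginal with respect to the latter is at most $Ce^{-t}$. Relative entropy is jointly lower semicontinuous under weak convergence, so the bound passes to the limit. $\square$

## Appendix

### A.1. Proof of Lemma 3.1

For a $C^1$ function $h$ of the energies, put $\mathcal D_ih:=x_i\partial_ih$. Consider a collision of the pair $(1,2)$, and let $s:=x_1+x_2$. Differentiating $\Pi_{12}h(x)=\mathsf E\,h(Tx)$ gives

$$\mathcal D_i\Pi_{12}h=\frac{x_i}s\,\Pi_{12}(\mathcal D_1h+\mathcal D_2h)\quad(i=1,2),\qquad\mathcal D_i\Pi_{12}h=\Pi_{12}\mathcal D_ih\quad(i\ge3).$$

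The operator $\Pi_{12}$ is self-adjoint, $(Tx)_1/s=\beta$ and $(Tx)_2/s=1-\beta$. Hence, for every bounded measurable $\mathbb R^N$-valued function $\Psi$,

$$\int\Psi\cdot\mathcal D(\Pi_{12}h)\,d\sigma_N=\mathsf E\int\Psi(Tx)\cdot T\,\mathcal Dh(x)\,d\sigma_N.$$

Iterate this identity along a fixed sequence of pairs, and then average over the sequence. Differentiation under this average is legitimate because the matrices are stochastic and $\nabla h_0$ is bounded on $\{\mathfrak m_1(x)=1\}$. We obtain

$$\int\Psi\cdot\mathcal Dh_t\,d\sigma_N=\mathsf E\int\Psi(K_tx)\cdot K_t\,\mathcal Dh_0(x)\,d\sigma_N.$$

Since $\mathcal Dh_t=h_tq^t$, this is (7). $\square$

### A.2. Proof of Lemma 3.2

In a collision of the pair $(i,j)$, the jump $\xi$ of $\mathfrak m_2$ satisfies

$$|\xi|\le(z_i^2+z_j^2)/N\le\mathfrak m_2.$$

The total jump rate is $N$. Therefore the integral of $\xi^2$ against the jump rates is at most $4\mathfrak m_4/N$. Since $\alpha_4=3/8$, formula (8) gives

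$$\mathcal G\mathfrak m_2=-\Delta_N\mathfrak m_2+\frac{3N}{2(N-1)}\mathfrak m_1^2.$$

These two facts prove (iii).

For (i), we have $\mathfrak m_1=0$ at all times. Expanding $(\mathfrak m_2+\xi)^3$ and using $\mathfrak m_2\mathfrak m_4\le\mathfrak m_6$, we find

$$\mathcal G(\mathfrak m_2^3)\le-\tfrac32\mathfrak m_2^3+16\,\mathfrak m_6/N.$$

Next, $\alpha_{12}=231/1024$ and $\mathfrak m_3^2\le\mathfrak m_2\mathfrak m_4\le\mathfrak m_2^{3/2}\mathfrak m_6^{1/2}$. By (8) and Young's inequality,

$$\mathcal G\mathfrak m_6\le-\tfrac{281}{256}\mathfrak m_6+50\,\mathfrak m_2\mathfrak m_4\le-1.09\,\mathfrak m_6+C_1\mathfrak m_2^3$$

for an absolute constant $C_1$. Put $V:=\mathfrak m_6+3C_1\mathfrak m_2^3$. Then

$$\mathcal GV\le-(1.09-48C_1/N)\,\mathfrak m_6-\tfrac76\cdot3C_1\mathfrak m_2^3\le-1.08\,V$$

as soon as $N\ge4800\,C_1$. Since $\mathfrak m_6\le V\le(1+3C_1)\mathfrak m_6$, (i) follows.

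For (ii), the log-convexity of moments gives $\mathfrak m_k\mathfrak m_{r-k}\le\mathfrak m_1\mathfrak m_{r-1}\le\mathfrak m_r^{1-1/r}$ for $1\le k<r$. Also, $2(1-2\alpha_{2r})\ge1/2$. Hence (8) implies $\mathcal G\mathfrak m_r\le-\frac14\mathfrak m_r+C_r'$, with $C_r'$ depending only on $r$, and (ii) follows. $\square$

### A.3. Proof of Lemma 3.3

Write $\operatorname{Ent}(g):=\int g\log\big(g/\int g\big)$. The logarithmic Sobolev inequality on the sphere, due to Mueller and Weissler (1982), reads

$$\operatorname{Ent}(\psi^2)\le\frac{2n}{n-1}\|\nabla\psi\|^2\le4\|\nabla\psi\|^2.\tag{22}$$

It implies $\operatorname{Var}(\psi)\le2\|\nabla\psi\|^2$. Put $J:=J(G)$.

(i) By Jensen's inequality,

$$H(G)\ge-2\log\int\sqrt G\ge2-2\int\sqrt G=\|\sqrt G-1\|^2.$$

By (22) and Hölder's inequality, $H(G)\le\int|\nabla\log G|^2G\le J^{1/6}$. If $J>\eta^{12}$, then $J^{1/6}\le\eta^{-10}J\le\rho$.

(ii) Set $y:=G^{1/12}$, so that $\|y\|_{12}=1$ and $\|\nabla y\|_{12}^{12}\le J$. Let $\mu$ be a median of $y$. Each of the functions $(y-\mu)_\pm^6$ vanishes on a set of measure at least $1/2$, so its squared $L^2$ norm is at most twice its variance. The Poincaré and Hölder inequalities then give

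$$\|y-\mu\|_{12}\le C\|\nabla y\|_{12}.$$

Moreover, $|\mu-1|\le\|y-\mu\|_{12}$. Hence $\psi:=(y-1)^6$ satisfies $\|\psi\|^2\le CJ$. By (22) and Hölder's inequality, also $\operatorname{Ent}(\psi^2)\le CJ$.

The even moments of $v_1$ under $\sigma_n$ do not exceed those of the standard Gaussian, so $\int e^{v_1^2/4}d\sigma_n\le\sqrt2$. The variational formula for entropy gives

$$\tfrac14\int v_1^2\psi^2\le\operatorname{Ent}(\psi^2)+\|\psi\|^2\log\sqrt2\le CJ.$$

Since $J\le1$, we also have

$$\int\psi^2\log_+\psi^2\le\operatorname{Ent}(\psi^2)+\big(1+\log_+\|\psi\|^2\big)\|\psi\|^2\le CJ.$$

On $U$, one has $|y-1|\ge\eta/C$, whence $1+G\le C\eta^{-12}\psi^2$. Everywhere, $\log_+G\le C+\log_+\psi^2$. This proves the first inequality in (ii), for a suitable $C_0$.

For the second, write $H(G)=\int(G\log G-G+1)$. The integrand is at most $(\frac12+C\eta)(G-1)^2$ on $U^c$, and at most $1+G\log_+G$ on $U$.

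(iii) By (i), we may assume that $J\le\eta^{12}$. On $U^c$, we have $(G-1)^2\le(4+C\eta)(\sqrt G-1)^2$. Thus (ii) gives $H(G)\le(2+C\eta)z+\rho$, where $z:=\|\sqrt G-1\|^2\le\eta^2$. It remains to observe that $\operatorname{Var}(\sqrt G)=z(1-z/4)$. $\square$

### A.4. Proof of Lemma 3.4

Consider the self-adjoint operators

$$\mathcal Aw:=\mathsf E[w(v_2)\mid v_1],\qquad\mathcal Bw:=\mathsf E[Pw\mid v_1]$$

on functions of $v_1$, with expectations taken under $\sigma_n$. Both annihilate odd functions. Let $(b)_j:=b(b+1)\cdots(b+j-1)$. The moments of the beta distribution give

$$\mathsf E[x_2^j\mid v_1]=\frac{(1/2)_j}{((n-1)/2)_j}(n-x_1)^j,\qquad P(x_1^j)=\frac{(1/2)_j}{(\ell/2)_j}R^j.$$

Furthermore, $R=x_1+(n-x_1)\zeta$, where $\zeta\in[0,1]$ is independent of $v_1$. Thus $\mathsf E[R^j\mid v_1]$ is a polynomial in $x_1$ whose coefficient of degree $j$ lies in $[0,1]$, and it has no terms of higher degree.

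Both operators therefore preserve the polynomials in $x_1$ of degree at most $j$, for every $j$. Being self-adjoint, they are diagonal in the basis of orthogonal polynomials in $x_1$, which is complete among even functions.

For $j\ge1$, the $j$th eigenvalue of $\mathcal A$ is $(-1)^j(1/2)_j/((n-1)/2)_j\le3/(n^2-1)$. Hence

$$\|S\|^2=\ell\|w\|^2+\ell(\ell-1)\langle w,\mathcal Aw\rangle\le(\ell+3)\|w\|^2.$$

The $j$th eigenvalue of $\mathcal B$ is at most $1/\ell$ for $j=1$, and at most $3/(\ell(\ell+2))$ for $j\ge2$. Since $PS=\ell Pw$,

$$\|PS\|^2=\ell^2\langle w,\mathcal Bw\rangle\le\ell\,\frac{\langle w,x_1\rangle^2}{\operatorname{Var}(x_1)}+3\|w\|^2.$$

Finally, $\operatorname{Var}(x_1)=2(n-1)/(n+2)\ge1/2$. $\square$
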